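\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\pl{\partial}
\newcommand\db{\bar\partial}
\newcommand\dd{{\mathrm d}}
\newcommand\dt{\delta}
\newcommand\ep{\epsilon}
\newcommand\kp{\kappa}
\newcommand\ld{\lambda}
\newcommand\Ld{\Lambda}
\newcommand\sm{\sigma}
\newcommand\Sm{\Sigma}
\newcommand\BC{\mathbb{C}}
\newcommand\BR{\mathbb{R}}
\newcommand\CN{\mathcal{N}}
\newcommand\CS{\mathcal{S}}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\bB{\mathbf{B}}
\newcommand\ddt{\frac{\dd}{\dd t}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

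\begin{document}

\title[Infinite-Time Singularities for Harmonic Map Flow]{Infinite-Time Singularities for Harmonic Map Flow from Surfaces of Positive Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 58E20, Secondary 35B44, 35K55}

\begin{abstract}
By a theorem of Eells and Wood, the harmonic map flow of a degree one map from a torus to the sphere must become singular. We prove that for an open set of initial maps the singularity forms at infinite time, and we determine its rate. On any closed oriented surface of positive genus, these solutions satisfy \(\log\max|\dd u(\,\cdot\,,t)|\sim2\sqrt{\pi B(b)t}\), where \(B(b)\) is the Bergman density at the bubble point. Every other degree one solution that is smooth for all time, with energy tending to \(4\pi\), blows up at least exponentially. For each degree \(d\) up to the genus, we obtain an open set of solutions with \(d\) bubbles, whose rate is given by the least eigenvalue of a \(d\times d\) matrix. No symmetry is assumed. In particular, Rupflin's convergence rate \(e^{-c\sqrt t}\) is attained.
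\end{abstract}

\maketitle

\section{Introduction}

A harmonic map from a closed oriented surface \((\Sm,g)\) to the unit sphere is a critical point of the Dirichlet energy \(E\). The gradient flow of \(E\) is the harmonic map flow
\begin{align}\label{eqn:flow}
\pl_tu=\Delta u+|\dd u|^2u~.
\end{align}
Struwe \cite{Struwe} constructed global weak solutions, which fail to be smooth or to subconverge smoothly only through the formation of bubbles. Eells and Wood \cite{EW} showed that there is no harmonic map of degree one from a torus to the sphere. This gave the first setting in which the flow was known to become singular. The argument is indirect, and does not say whether the singularity occurs at finite or at infinite time.

In \cite{Rupflin}, Rupflin proved a {\L}ojasiewicz inequality near a single bubble on a surface of positive genus, building on her work with Malchiodi and Sharp \cite{MRS}. For degree one maps from a flat torus with energy below \(12\pi\), she obtained an alternative \cite[Corollary~1.6]{Rupflin}. Either a bubble forms in finite time, or the flow converges to a bubble tree at the rate \(O(e^{-c\sqrt t})\). This leaves open whether the second case occurs, and whether the rate is attained.

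In \cite{RW}, Rupflin and Woodward proved a sharp quantitative stability theorem for degree one maps of almost minimal energy. They use a modified flow in which the domain metric also evolves. The flow \eqref{eqn:flow} from the torus is also studied in the thesis \cite{Lin}. We are not aware of an earlier proof that some solution in the Eells--Wood class is smooth for all time.

In this paper, we show that infinite-time blow-up is a stable phenomenon on every surface of positive genus, and compute its rate. The rate depends on the Bergman kernel of \(\Sm\). For distinct points \(\bb=(b_1,\ldots,b_d)\), let \(\nu(\bb)\) be the least eigenvalue of the matrix of values of this kernel at \((b_i,b_j)\); see Section~\ref{subsec:Bergman}. For one point on a flat torus, \(\nu\) is the reciprocal of the area.

\begin{thm}\label{thm:intro}
Let \((\Sm,g)\) be a closed oriented surface of genus \(\gamma\geq1\), and let \(1\leq d\leq\gamma\). There is a nonempty open set of smooth maps \(\Sm\to S^2\) of degree \(d\) whose harmonic map flow is smooth for all time and forms \(d\) bubbles, at distinct points \(\bb\), as \(t\to\infty\). These solutions satisfy
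\begin{align}\label{eqn:rate}
\lim_{t\to\infty}\frac{\log\max|\dd u(\,\cdot\,,t)|}{\sqrt t}
=\lim_{t\to\infty}\frac{-\log\bigl(E(u(t))-4\pi d\bigr)}{2\sqrt t}
=2\sqrt{\pi\nu(\bb)}~.
\end{align}
When \(d=1\), any solution that is smooth for all time, with energy tending to \(4\pi\), either satisfies \eqref{eqn:rate} or has \(\max|\dd u(\,\cdot\,,t)|\) growing at least exponentially.
\end{thm}

Theorems~\ref{thm:main} and \ref{thm:degree-one} give the full statements, including a criterion on the initial map. We do not decide whether the exponential alternative occurs, nor whether the solutions satisfying \eqref{eqn:rate} are dense among those of small energy.

More is known for maps from a disc. Chang, Ding and Ye \cite{CDY} found equivariant solutions that blow up in finite time, and D\'avila, del Pino and Wei \cite{DDW} constructed finite-time singularities on planar domains without symmetry. For equivariant infinite-time blow-up in the unit disc, the bubble scale \(e^{-(2+o(1))\sqrt t}\) was derived formally by van den Berg, Hulshof and King \cite{BHK} and studied rigorously by Angenent and Hulshof \cite{AH}. This agrees with \eqref{eqn:rate}, since the Bergman density of the disc is \(1/\pi\) at the centre. The equivariant problem is a scalar equation with a comparison principle. No such reduction is available here.

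Our proof follows the ratio of the excess energy \(E-4\pi d\) to the variance of the map. This ratio is almost monotone, as is the Dirichlet quotient used by Foias and Saut \cite{FS}. It decreases at a definite rate unless the map nearly solves a nonlinear eigenvalue problem, and this problem degenerates to the eigenvalue problem for a finite matrix. Lee and Tsai \cite{LT} carry out a reduction of this kind for barrier curves in Lagrangian mean curvature flow, where it also leads to a \(\sqrt t\) law. The use of the antiholomorphic energy goes back to Topping \cite{Topping}; see also \cite{SW}. The Bergman kernel appears in the energy expansion of a single bubble in \cite{MRS,Rupflin}.

Section~\ref{sec:maps} collects the identities for maps to the sphere and introduces the Bergman matrix. Section~\ref{sec:flow} recalls the regularity theory and derives the evolution of the quotient. Section~\ref{sec:initial} constructs the initial maps. Section~\ref{sec:asymptotic} analyzes maps whose tension is small compared with their excess energy. The main theorems are proved in Section~\ref{sec:main}.

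{\it Conventions}. Constants \(c,C>0\) may change from line to line. Integrals are over \(\Sm\) with respect to the area form \(\dd A\), unless \(\dd x\dd y\) is written. We write \(\|\cdot\|_p\) for the \(L^p\) norm, \(\bar f\) for the mean value of a map named \(u\) or \(F\), and \([a]\) for the unit point mass at \(a\). On other symbols, a bar denotes complex conjugation. Sets of smooth maps carry the \(C^\infty\) topology.

\section{Maps from a Surface to the Sphere}\label{sec:maps}

\subsection{The Antiholomorphic Energy and the Variance}

For a smooth map \(u:\Sm\to S^2\subset\BR^3\), let \(e(u)=\frac12|\dd u|^2\), \(E(u)=\int e(u)\) and \(\tau=\Delta u+|\dd u|^2u\). The antiholomorphic part of \(\dd u\) is the \(\BR^3\)-valued \(1\)-form given in a holomorphic coordinate \(z=x+iy\) by
\[
\psi=\tfrac12(u_x+u\times u_y)\,\dd x+\tfrac12(u_y-u\times u_x)\,\dd y~.
\]
One has \(|\psi|^2\dd A=e(u)\,\dd A-u\cdot(u_x\times u_y)\,\dd x\dd y\). Set
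\[
\dt=\|\psi\|_2~,\qquad T=\|\tau\|_2~,\qquad \sm=\|u-\bar u\|_2~.
\]
Then \(\dt^2=E(u)-4\pi\deg u\) and \(\sm^2=|\Sm|(1-|\bar u|^2)\). The quantities \(\dt\) and \(\sm\) also make sense for \(H^1\) maps.

The stereographic coordinate \(w=(u^1+iu^2)/(1+u^3)\) is holomorphic on \(S^2\). Its differential sends \(\psi\) to \(\db w\), and
\begin{align}\label{eqn:stereo}
|\psi|^2\,\dd A=\frac{8|w_{\bar z}|^2}{(1+|w|^2)^2}\,\dd x\dd y~.
\end{align}

\begin{lem}\label{lem:div-curl}
The form \(\psi\) satisfies
\begin{align}\label{eqn:div-curl}
2\dv\psi=\tau-2|\psi|^2u\quad\text{and}\quad 2*\dd\psi=-u\times\tau~.
\end{align}
If \(\dt\) is sufficiently small, then \(\|\psi\|_{H^1}\leq C(T+\dt)\).
\end{lem}

\begin{proof}
The identities are conformally covariant, so we may take \(g=\dd x^2+\dd y^2\). Then \(2\dv\psi=\Delta u+2u_x\times u_y\), and \(2u_x\times u_y=(|\dd u|^2-2|\psi|^2)u\). Also, \(2*\dd\psi=-u\times\Delta u\). This proves \eqref{eqn:div-curl}.

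The elliptic estimate for \(\dd+\dd^*\), applied to each component, gives \(\|\psi\|_{H^1}\leq C(T+\|\psi\|_4^2+\dt)\). Since \(\|\psi\|_4^2\leq C\dt\|\psi\|_{H^1}\), the middle term can be absorbed.
\end{proof}

When \(\dt,\sm>0\), define
\begin{align}\label{fct:quotient}
q=\frac{\dt^2}{\sm^2}~,\quad L=\log\frac1\sm~,\quad \Ld=\log\frac1\dt~,\quad Y=\frac{qL}{\pi}~,\quad X=\frac{\|\tau+2q(u-\bar u)\|_2^2}{\dt^2}~.
\end{align}
Thus \(X\) measures the error in the eigenvalue equation \(\tau=-2q(u-\bar u)\).

\begin{lem}\label{lem:variance}
Suppose that \(\dt\) and \(\sm\) are positive and sufficiently small. Then
\begin{align}\label{eqn:variance}
\int\tau\cdot(u-\bar u)=-2\dt^2+R~,\quad\text{where}\quad 0\leq R\leq C\sm(T^2+\dt^2)~.
\end{align}
Moreover,
\begin{align}\label{eqn:X}
X=\frac{T^2}{\dt^2}-4q+\frac{4R}{\sm^2}\quad\text{and}\quad T^2\geq\min\{1,q\}\,\dt^2~.
\end{align}
\end{lem}

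\begin{proof}
By \eqref{eqn:div-curl}, \(\int\tau=2\int|\psi|^2u\). Since \(\tau\cdot u=0\), the left-hand side of \eqref{eqn:variance} is \(-2\int|\psi|^2u\cdot\bar u\). Hence
\[
R=\int|\psi|^2|u-\bar u|^2+(1-|\bar u|^2)\dt^2~.
\]
The bound on \(R\) follows from \(\|u-\bar u\|_4^2\leq2\sm\), Lemma~\ref{lem:div-curl} and the embedding \(H^1\subset L^4\). Expanding the square in the definition of \(X\) gives the first formula in \eqref{eqn:X}. Finally, if \(T\leq\dt\), then \(R\leq\dt^2\). In this case \eqref{eqn:variance} gives \(T\sm\geq\dt^2\), that is, \(T^2\geq q\dt^2\).
\end{proof}

\subsection{The Bergman Matrix}\label{subsec:Bergman}

For a \(1\)-form \(f\,\dd z\) or \(f\,\dd\bar z\), use the conformally invariant norm \((\int|f|^2\dd x\dd y)^{1/2}\). Let \(\alpha_k=f_k\,\dd z\), \(k=1,\ldots,\gamma\), be an orthonormal basis of the holomorphic \(1\)-forms.

A \emph{configuration} is a tuple \(\ba=(a_1,\ldots,a_d)\) of distinct points. Near each \(a_i\), fix a holomorphic coordinate with \(g=|\dd z|^2\) at \(a_i\). Define
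\[
P_{ki}=f_k(a_i)\quad\text{and}\quad\bB=\bB(\ba)=P^*P~.
\]
A change of these coordinates conjugates \(\bB\) by a diagonal unitary matrix. Hence the eigenvalues of its principal submatrices are well defined, and they are continuous in \(\ba\).

\begin{defn}
Let \(\CS(\ba)\) be the finite set of eigenvalues of all principal submatrices of \(\bB\), including \(\bB\) itself. Let \(\nu(\ba)\) be the least eigenvalue of \(\bB\). Let \(\nu'(\ba)\) be the least eigenvalue occurring among the proper principal submatrices, with \(\nu'=\infty\) if \(d=1\). We call \(\ba\) \emph{nondegenerate} if \(\nu(\ba)>0\), and \emph{admissible} if \(0<\nu(\ba)<\nu'(\ba)\).
\end{defn}

By Cauchy interlacing, \(\nu=\min\CS\), and every other element of \(\CS\) is at least \(\nu'\). A vector \(\ell\) with \(\ell^*\bB\ell<\nu'|\ell|^2\) has no zero entry. For \(d=1\), \(\nu(a)\) is the Bergman density \(B(a)=\sum_k|f_k(a)|^2\). It is positive, because the holomorphic \(1\)-forms have no common zero when \(\gamma\geq1\). Thus every single point is admissible.

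\begin{lem}\label{lem:admissible}
Admissible configurations exist for every \(d\leq\gamma\).
\end{lem}

\begin{proof}
Let \(d\geq2\). Choose a coordinate centred at a point that is not a Weierstrass point. The derivatives of \((f_1,\ldots,f_\gamma)\) of orders \(0,\ldots,\gamma-1\) at this point are linearly independent. Place \(a_j\) at \(z=js\), where \(s>0\) is small.

Take any \(m\) columns of \(P\). By Newton's interpolation formula, they form a matrix \(P_s\,\mathrm{diag}(1,s,\ldots,s^{m-1})M_s\). The columns of \(P_s\) are divided differences, and converge to independent vectors as \(s\to0\). The matrix \(M_s\), which includes the normalization of the coordinates, converges to an invertible matrix. So the least singular value of these columns is comparable to \(s^{m-1}\). Hence \(\nu\) is comparable to \(s^{2d-2}\), and \(\nu'\) to \(s^{2d-4}\).
\end{proof}

\subsection{Bubbling}

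We will use the energy identity and the no-neck theorem in the following form.

\begin{thm}[\cite{DT,QT,LW}]\label{thm:bubbling}
Let \(u_n:\Sm\to S^2\) be smooth maps with bounded energy and \(\|\tau(u_n)\|_2\to0\). A subsequence converges to a smooth harmonic map \(u_\infty\), locally in \(H^1\cap L^\infty\), away from finitely many points. In a coordinate disc around each of these points,
\[
u_n-u_\infty-\sum_j\Bigl(\omega_j\Bigl(\frac{z-z_{j,n}}{r_{j,n}}\Bigr)-\omega_j(\infty)\Bigr)\to0\quad\text{in }H^1\cap L^\infty~.
\]
Here the \(\omega_j\) are finitely many nonconstant harmonic spheres, \(z_{j,n}\) tends to the point, and \(r_{j,n}\to0\). The measures \(e(u_n)\dd A\) converge to \(e(u_\infty)\dd A\) plus an atom of mass \(\sum_jE(\omega_j)\) at each such point.
\end{thm}

Each \(\omega_j\) is holomorphic or antiholomorphic, and has energy \(4\pi|\deg\omega_j|\).

\section{Harmonic Map Flow}\label{sec:flow}

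\subsection{Existence and Regularity}

By a solution of \eqref{eqn:flow} we mean Struwe's solution \cite{Struwe} with smooth initial data. It is defined for all \(t\geq0\), and is smooth away from finitely many points of space-time. It is continuous in \(L^2\) and right-continuous in \(H^1\). There is an \(\ep_0>0\) with the following two properties (see also \cite{LWbook}).
\begin{itemize}
\item The energy is nonincreasing, and drops by at least \(\ep_0\) at each singular time.
\item If \(u\) is smooth on \([t-r^2,t]\), \(r\leq\ep_0\), and its energy in the ball \(B_r(x)\) is at most \(\ep_0\) throughout this interval, then \(|\dd u(x,t)|\leq C/r\).
\end{itemize}
For a Lipschitz function \(f\), integration by parts gives
\begin{align}\label{eqn:local-energy}
\Bigl|\ddt\int f\,e(u)+\int f|\tau|^2\Bigr|\leq\mathrm{Lip}(f)\sqrt{2E}\;T
\end{align}
at smooth times. At a singular time, \(\sm\) is continuous. By Fatou's lemma, \(\dt\) can only jump downward, and the same holds for \(\int f\,e(u)\) when \(f\geq0\). Hence \(q\) and \(Y\) can only jump downward, as long as \(0<\sm<1\).

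\subsection{The Evolution of the Quotient}

At smooth times, \(\ddt\dt^2=-T^2\) and \(|\ddt\sm|\leq T\).

\begin{lem}\label{lem:evolution}
At a smooth time at which \(0<q\leq1\) and \(\sm\) is sufficiently small,
\begin{align}
\ddt L&=2q-\frac{R}{\sm^2}\leq2q~,\label{eqn:L}\\
\ddt\log q&\leq-\frac X2+C\sm q~,\label{eqn:q}\\
\ddt\log Y&\leq-\frac X2+\frac{Cq}{L}~.\label{eqn:Y}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eqn:variance}, \(\ddt\sm^2=-4\dt^2+2R\), which is \eqref{eqn:L}. Together with \eqref{eqn:X}, this gives
\[
\ddt\log q=-\frac{T^2}{\dt^2}+4q-\frac{2R}{\sm^2}=-X+\frac{2R}{\sm^2}~.
\]
Since \(T^2\leq(X+4)\dt^2\), we have \(R/\sm^2\leq C\sm q(X+1)\). This proves \eqref{eqn:q}. Adding \(\ddt\log L\leq2q/L\) and using \(\sm\leq1/L\) gives \eqref{eqn:Y}.
\end{proof}

\section{The Initial Maps}\label{sec:initial}

We will work in the following neighborhoods of a configuration. They are defined by upper bounds only, so that the loss of a bubble does not force a solution to leave them.

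\begin{defn}
Let \(\CN_\ep(\ba)\) be the set of \(u\in H^1(\Sm,S^2)\) such that \(\dt\leq\ep\), \(\sm\leq\ep\), and
\begin{align}\label{eqn:neighborhood}
\int f\,e(u)\leq4\pi\sum_{i=1}^df(a_i)+\ep
\end{align}
for every \(1\)-Lipschitz function \(f:\Sm\to[0,1]\).
\end{defn}

Fix cutoff functions \(\zeta_1,\ldots,\zeta_d\) with disjoint supports, such that \(\zeta_i\) is supported in the coordinate disc around \(a_i\) and equals \(1\) near \(a_i\).

\begin{lem}\label{lem:initial}
Let \(\ba\) be admissible. There are smooth maps \(u_s\) of degree \(d\) such that, as \(s\to0^+\), \(u_s\in\CN_{o(1)}(\ba)\) and \(Y(u_s)\to\nu(\ba)\).
\end{lem}

\begin{proof}
Let \(\ell\) be a unit eigenvector of \(\bB\) for \(\nu(\ba)\). It has no zero entry. Centre the \(i\)-th coordinate at \(a_i\), and let \(\phi_0=-\pi\sum_k(P\ell)_k\bar\alpha_k\). For holomorphic \(f\), one has \(\int z^{-1}(\zeta_i)_{\bar z}f\,\dd x\dd y=-\pi f(a_i)\). Therefore the smooth \((0,1)\)-form \(\phi_0-\sum_i\ell_iz^{-1}\db\zeta_i\) has zero pairing with every \(\alpha_k\). By Hodge theory, it equals \(\db v_1\) for a smooth function \(v_1\). The function \(v=v_1+\sum_i\zeta_i\ell_i/z\) satisfies \(\db v=\phi_0\) away from \(\ba\).

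Let \(u_s\) be the map with stereographic coordinate \(w=sv\). Near \(a_i\), \(1/w=z/(s(\ell_i+zv_1))\). So \(u_s\) is smooth, and it has degree \(d\). By \eqref{eqn:stereo} and dominated convergence,
\[
\dt^2=(8\pi^2\nu(\ba)+o(1))\,s^2~.
\]
Moreover, \(|u_s-e_3|^2=4s^2|v|^2/(1+s^2|v|^2)\) and \(\|u_s-e_3\|_1=O(s)\). Hence \(\sm^2=(8\pi+o(1))s^2\log(1/s)\), and \(Y\to\nu(\ba)\).

After rescaling by \(s\) at \(a_i\), the maps converge to \(w=\ell_i/z\). Since the total energy tends to \(4\pi d\), we have \(e(u_s)\dd A\to4\pi\sum_i[a_i]\). This convergence is uniform on the test functions in \eqref{eqn:neighborhood}.
\end{proof}

\section{Asymptotic Analysis of Almost Harmonic Maps}\label{sec:asymptotic}

The next proposition identifies the limit of \(Y\) when the tension is small compared with \(\dt\).

\begin{prop}\label{prop:limit}
Let \(\ba\) be nondegenerate, and let \(\ep_n\to0\). Let \(u_n\in\CN_{\ep_n}(\ba)\) be smooth nonconstant maps with \(T\leq\ep_n\dt\). Along a subsequence, \(\dt>0\) and the following hold.
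\begin{enumerate}
\item[(a)] \(L/\Ld\to1\), and \(Y\) converges to a finite limit \(Y_\infty\geq\nu(\ba)\).
\item[(b)] If \(X/q\to0\), then \(Y_\infty\in\CS(\ba)\).
\item[(c)] If \(Y_\infty<\nu'(\ba)\), there is an \(r>0\) such that, for large \(n\), the energy of \(u_n\) in every ball of radius \(2r\dt\) is at most \(\ep_0/2\).
\end{enumerate}
\end{prop}

\begin{proof}
We omit the index \(n\), and pass to subsequences freely. After rotating the target, \(\bar u\) is a positive multiple of \(e_3\).

{\textit{Step 1: the bubble scales}}.
Apply Theorem~\ref{thm:bubbling}. Since \(\sm\to0\), the body map is the constant \(e_3\). By \eqref{eqn:neighborhood}, bubbles form only at the points \(a_i\), with total energy at most \(4\pi\) at each. So there is at most one bubble at each \(a_i\). It is holomorphic because \(\dt\to0\), and hence is a M\"obius transformation with value \(e_3\) at infinity.

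Translate the \(i\)-th coordinate by \(o(1)\) so that the bubble has its pole at \(z=0\). Then there is a complex number \(\ld_i\to0\) such that \(u\) is \(o(1)\)-close in \(H^1\cap L^\infty\), on the \(i\)-th disc, to the map \(w=\ld_i/z\). Put \(\ld_i=0\) if there is no bubble at \(a_i\), and let \(\ld=(\ld_1,\ldots,\ld_d)\).

Let \(\chi\) be a cutoff function which vanishes on the discs \(|z|\leq|\ld_i|\) and equals \(1\) outside the discs \(|z|\leq2|\ld_i|\). We take it to be a fixed function of \(|z|/|\ld_i|\) in each chart containing a bubble. On its support, \(|w|\leq2\). Thus \(\tilde w=\chi w\) is a smooth function on \(\Sm\), and
\[
\db\tilde w=\phi+\xi~,\quad\text{where}\quad\phi=\chi\,\db w\quad\text{and}\quad\xi=w\,\db\chi~.
\]
In a chart, we identify a \((0,1)\)-form with its coefficient. By \eqref{eqn:stereo}, \(\|\phi\|_2\leq C\dt\). On the support of \(\db\chi\), we have \(w=\ld_i/z+o(1)\). Since \(\int z^{-1}\chi_{\bar z}\,\dd x\dd y=\pi\), every fixed smooth function \(f\) on the \(i\)-th disc satisfies
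\begin{align}\label{eqn:residue}
\int\xi f\,\dd x\dd y=\pi\ld_if(a_i)+o(|\ld|)~.
\end{align}
By Stokes' theorem, \(\int\db\tilde w\wedge\alpha_k=0\). Hence the component of \(\phi\) along \(\bar\alpha_k\) is
\begin{align}\label{eqn:component}
\int\phi f_k\,\dd x\dd y=-\pi(P\ld)_k+o(|\ld|)~.
\end{align}
As \(P\) is injective, Bessel's inequality gives \(|\ld|\leq C\dt\). In particular, \(\dt>0\) if there is a bubble. If there is none, the degree is zero and \(\dt^2=E>0\). We may assume that \(\ld/\dt\to\ell\in\BC^d\).

{\textit{Step 2: the limit of \(\psi\)}}.
By Lemma~\ref{lem:div-curl}, \(\psi/\dt\) is bounded in \(H^1\). So it converges in \(L^2\) to a form \(\psi_\infty\) of norm one. By \eqref{eqn:div-curl} and \(T/\dt\to0\), \(\psi_\infty\) is closed and coclosed.

The form \(\phi\) is obtained from \(\psi\) by applying \(\chi\) times the differential of the stereographic coordinate. This linear map is bounded, and converges almost everywhere to the differential at \(e_3\). Hence \(\phi/\dt\) converges in \(L^2\) to \(\varphi=\frac12(\psi^1_\infty+i\psi^2_\infty)\), which is a harmonic \((0,1)\)-form. By \eqref{eqn:component} and \eqref{eqn:stereo},
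\begin{align}\label{eqn:limit-form}
\varphi=-\pi\sum_k(P\ell)_k\bar\alpha_k\quad\text{and}\quad8\pi^2\,\ell^*\bB\ell=1~.
\end{align}
It follows that \(\ell\neq0\) and \(\varphi(a_i)=-\pi(\bB\ell)_i\).

{\textit{Step 3: the variance}}.
Let \(\Gamma=\sum_i\zeta_i\chi\ld_i/z\) and \(F=\tilde w-\Gamma\). Then
\[
\db F=\phi-\sum_i\frac{\ld_i}{z}\,\db\zeta_i+\sum_i\zeta_i\Bigl(w-\frac{\ld_i}{z}\Bigr)\db\chi~.
\]
The first two terms are \(O(\dt)\) in \(L^2\). The \(i\)-th summand of the last term is \(o(1/|\ld_i|)\), and is supported in \(|z|\leq2|\ld_i|\). Green's formula and an integration by parts give
\[
|F(x)-\bar F|\leq C\int\frac{|\db F(x')|}{\dist(x,x')}\,\dd A(x')~.
\]
Let \(r_i\) be the distance to the \(i\)-th pole. We conclude that
\begin{align}\label{eqn:Green}
|F-\bar F|\leq G+o(1)\sum_i\frac{|\ld_i|}{|\ld_i|+r_i}~,\quad\text{where }\|G\|_2=O(\dt)~.
\end{align}
Since \(\|\Gamma\|_1=O(\dt)\), this gives \(\|\tilde w-\bar F\|_1=O(\dt)\).

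Fix \(K\geq2\), and let \(D_K\) be the union of the discs \(|z|\leq K|\ld_i|\). For large \(n\), \(|w|\leq2/K\) outside \(D_K\). Identifying \(\BR^3\) with \(\BC\times\BR\), we obtain
\begin{align}\label{eqn:linearize}
|u-e_3-(2\tilde w,0)|\leq\frac CK|\tilde w|+C\,\mathbf 1_{D_K}~,
\end{align}
with \(C\) independent of \(K\). The function \(u^1+iu^2\) has mean zero. Integrating \eqref{eqn:linearize} for one large \(K\) therefore shows that \(\bar F=O(\dt)\).

Since \(|\ld_i|/\dt\to|\ell_i|\), we have \(|\ld_i|^2\log(1/|\ld_i|)=(|\ell_i|^2+o(1))\dt^2\Ld\). This also holds when \(\ell_i=0\). Hence
\[
\|\zeta_i\chi\ld_i/z\|_2^2=(2\pi|\ell_i|^2+o(1))\dt^2\Ld~,
\]
and \eqref{eqn:Green} gives
\begin{align}\label{eqn:tilde-w}
\|\tilde w-\Gamma\|_2=o(\dt\sqrt\Ld)\quad\text{and}\quad\|\tilde w\|_{L^2(\mathrm{supp}\,\dd\zeta_i)}=O(\dt)~.
\end{align}
Now take the \(L^2\) norm of \eqref{eqn:linearize}, let \(n\to\infty\), and then let \(K\to\infty\). This yields \(\|u-e_3-(2\Gamma,0)\|_2=o(\dt\sqrt\Ld)\). The mean of \(\Gamma\) is \(O(\dt)\), so \(e_3\) may be replaced by \(\bar u\). Therefore
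\begin{align}\label{eqn:local-variance}
\int\zeta_i|u-\bar u|^2=(8\pi|\ell_i|^2+o(1))\dt^2\Ld\quad\text{and}\quad\sm^2=(8\pi|\ell|^2+o(1))\dt^2\Ld~.
\end{align}
Thus \(L/\Ld\to1\). By \eqref{eqn:limit-form},
\[
Y\to Y_\infty=\frac1{8\pi^2|\ell|^2}=\frac{\ell^*\bB\ell}{|\ell|^2}~,
\]
which proves (a).

If \(Y_\infty<\nu'(\ba)\), then \(\ell\) has no zero entry, and every \(|\ld_i|\) is comparable to \(\dt\). Part (c) now follows from the \(H^1\) closeness in Step~1.

{\textit{Step 4: the eigenvalue equation}}.
Suppose that \(X/q\to0\). In the \(i\)-th chart, write \(\psi^3=\psi^3_x\,\dd x+\psi^3_y\,\dd y\) and \(\Psi=\psi^3_x+i\psi^3_y\). Where \(w\) is finite,
\[
\Psi=-\frac{4\bar w\,w_{\bar z}}{(1+|w|^2)^2}~.
\]
The third components of the two equations \eqref{eqn:div-curl} combine to
\[
4\Psi_z\,\dd x\dd y=\bigl(\tau^3-\sqrt{-1}\,(u\times\tau)^3-2|\psi|^2u^3\bigr)\dd A~.
\]
Multiplying by \(\zeta=\zeta_i\) and integrating gives
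\begin{align}\label{eqn:test}
\int\zeta\bigl(\tau^3-\sqrt{-1}\,(u\times\tau)^3\bigr)=2\int\zeta|\psi|^2u^3-4\int\zeta_z\Psi\,\dd x\dd y~.
\end{align}

For the left-hand side, note that \(\tau^3=-\tau\cdot(u-e_3)\) and \((u\times\tau)^3=((u-e_3)\times\tau)^3\). We have \(|e_3-\bar u|\leq C\sm^2\), and \(T\sm=O(\dt^2)\) by \eqref{eqn:X}. So replacing \(e_3\) by \(\bar u\) produces an error \(o(\dt^2)\). Replacing \(\tau\) by \(-2q(u-\bar u)\) produces an error of at most \(C\sqrt X\,\dt\sm=C\sqrt{X/q}\,\dt^2=o(\dt^2)\). By \eqref{eqn:local-variance}, the left-hand side equals
\[
2q\int\zeta|u-\bar u|^2+o(\dt^2)=\bigl(16\pi^2Y_\infty|\ell_i|^2+o(1)\bigr)\dt^2~.
\]

For the right-hand side, use \eqref{eqn:stereo}, Step~2 and \eqref{eqn:tilde-w}. It equals
\[
16\dt\int\bigl(\zeta\bar\phi+\zeta_z\overline{\tilde w}\bigr)\varphi\,\dd x\dd y+o(\dt^2)~.
\]
Since \(\varphi\) is antiholomorphic, \(\int(\zeta\overline{\tilde w})_z\,\varphi\,\dd x\dd y=0\). Hence the integral above is \(-\int\zeta\bar\xi\varphi\,\dd x\dd y\), which by \eqref{eqn:residue} is \(-\pi\bar\ld_i\varphi(a_i)+o(\dt)\). The right-hand side of \eqref{eqn:test} is therefore \((16\pi^2\bar\ell_i(\bB\ell)_i+o(1))\dt^2\).

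Comparing the two sides gives \(\bar\ell_i(\bB\ell-Y_\infty\ell)_i=0\) for every \(i\). So the nonzero entries of \(\ell\) form an eigenvector of the corresponding principal submatrix, with eigenvalue \(Y_\infty\). This proves (b).
\end{proof}

\begin{cor}\label{cor:gap}
Let \(\ba\) be nondegenerate and let \(\theta>0\). There is an \(\eta\in(0,1)\) such that every smooth nonconstant \(u\in\CN_\eta(\ba)\) has \(\dt>0\) and satisfies the following.
\begin{enumerate}
\item[(a)] If \(T\leq\eta\dt\), then \(Y\geq\nu(\ba)/2\) and \(q\Ld\geq\nu(\ba)\).
\item[(b)] If \(q\leq\eta\) and \(\dist(Y,\CS(\ba))\geq\theta\), then \(X\geq\eta q\).
\item[(c)] \(T^2\geq c\,\dt^2/\Ld\), where \(c=c(\ba)>0\).
\end{enumerate}
\end{cor}

\begin{proof}
If positivity of \(\dt\), (a) or (b) failed along a sequence \(\eta_n\to0\), we would contradict Proposition~\ref{prop:limit}. Here we use that \(\dt=0\) implies \(T=0\). For (b), we also use \(T^2\leq(X+4q)\dt^2\). Part (c) follows from (a) and \eqref{eqn:X} when \(T\leq\eta\dt\), and is immediate otherwise.
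\end{proof}

For a single bubble, part (c) is a case of Rupflin's inequality \cite[Theorem~1.1]{Rupflin}.

\section{Proof of the Main Result}\label{sec:main}

We first show that a solution starting near a nondegenerate configuration remains near it. At this stage, bubbles may still be lost in finite time.

\begin{prop}\label{prop:stability}
Let \(\ba\) be nondegenerate and let \(\ep>0\). There is an \(\ep'>0\) such that every solution with \(u(0)\in\CN_{\ep'}(\ba)\) stays in \(\CN_\ep(\ba)\). As \(t\to\infty\), \(\dt\to0\), \(u(t)\) converges to a constant in \(L^2\), and
\[
e(u(t))\,\dd A\to4\pi\sum_{i\in I}[b_i]~,
\]
where \(I\subset\{1,\ldots,d\}\) and \(\dist(a_i,b_i)\leq\ep\).
\end{prop}

\begin{proof}
We may assume that \(\ep\) is small enough for Corollary~\ref{cor:gap}(c) to apply. While \(u\) is nonconstant and lies in \(\CN_\ep(\ba)\),
\[
T\leq C\sqrt\Ld\,\frac{T^2}{\dt}=-2C\sqrt{\log(1/\dt)}\;\ddt\dt~.
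\]
Hence \(\int T\,\dd t\leq C\int_0^{\ep'}\sqrt{\log(1/s)}\,\dd s\), which tends to zero with \(\ep'\). The quantity \(\dt\) does not increase. By \eqref{eqn:local-energy}, \(\sm\) and the left-hand side of \eqref{eqn:neighborhood} increase by at most \(C\int T\,\dd t\). For small \(\ep'\), the solution therefore never leaves \(\CN_\ep(\ba)\).

Corollary~\ref{cor:gap}(c) now gives \(\dt\to0\). Since \(\int_0^\infty T\,\dd t<\infty\), \(u(t)\) converges in \(L^2\). By \eqref{eqn:local-energy}, the energy measures also converge.

Apply Theorem~\ref{thm:bubbling} along times at which \(T\to0\). The body map is smooth, lies in \(\CN_\ep(\ba)\), and has \(\dt=0\). By Corollary~\ref{cor:gap}, it is constant. So the limiting measure is a sum of atoms of mass \(4\pi\), possibly with repetitions. It satisfies \eqref{eqn:neighborhood} with an error that tends to zero with \(\ep'\). For small \(\ep'\), this forces the atoms to lie near distinct points of \(\ba\).
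\end{proof}

\begin{prop}\label{prop:rate}
Let \(\ba\) be nondegenerate. There are \(\kp\in(0,1)\) and \(\ep'>0\) with the following property. Suppose that \(u(0)\in\CN_{\ep'}(\ba)\) is nonconstant and \(q(0)\leq\kp\). Then the configuration \(\bb=(b_i)_{i\in I}\) of Proposition~\ref{prop:stability} is nonempty, and there is a \(\nu_*\in\CS(\bb)\) such that
\begin{align}\label{eqn:limit-rate}
Y\to\nu_*~,\qquad\frac{L}{\sqrt t}\to2\sqrt{\pi\nu_*}~,\qquad\Ld=L+O(\log L)~.
\end{align}
Moreover, let \(y>0\) with \(y\notin\CS(\ba)\). If \(\ep'\) is sufficiently small depending on \(y\), then \(Y(0)\leq y\) implies \(Y(t)\leq y\) for all \(t\).
\end{prop}

\begin{proof}
{\textit{Step 1: the quotient stays small}}.
Let \(\eta\) be given by Corollary~\ref{cor:gap} for \(\theta=1\), and let \(\kp=\eta/2\). By Proposition~\ref{prop:stability}, we may assume that \(u\) stays in \(\CN_\ep(\ba)\), with \(\ep\) as small as we wish.

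If \(\kp/2\leq q\leq2\kp\), then \(Y=qL/\pi\) exceeds \(\max\CS(\ba)+1\), and so \(X\geq\eta q\). By \eqref{eqn:q}, \(q\) is then decreasing. Thus \(q\leq\kp\) as long as \(\sm>0\). By \eqref{eqn:L}, \(\sm\) cannot vanish in finite time. Since \(L\to\infty\), \eqref{eqn:L} also gives
\begin{align}\label{eqn:q-integral}
\int^\infty q\,\dd t=\infty~.
\end{align}

{\textit{Step 2: \(Y\) decreases away from \(\CS\)}}.
Given \(\theta>0\), combine \eqref{eqn:Y} with Corollary~\ref{cor:gap}(b). If \(\ep\) is small depending on \(\theta\), then
\begin{align}\label{eqn:decrease}
\ddt\log Y\leq-\frac{\eta(\theta)}4\,q\quad\text{whenever }q\leq\eta(\theta)\text{ and }\dist(Y,\CS(\ba))\geq\theta~.
\end{align}
When \(Y\) is bounded, the condition \(q\leq\eta(\theta)\) is automatic for small \(\ep\). Taking \(\theta=\frac12\dist(y,\CS(\ba))\) proves the last assertion of the proposition.

Taking \(\theta=1\) and using \eqref{eqn:q-integral}, we find that \(Y\leq\max\CS(\ba)+1\) for large \(t\). Hence \(q\to0\). If \(I\) were empty, the degree would eventually be zero. Then \(\dt^2=E\geq c\sm^2\) by the Poincar\'e inequality, which is a contradiction.

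{\textit{Step 3: the limit of \(Y\)}}.
The configuration \(\bb\) is nondegenerate by continuity, and \(u(t)\in\CN_{o(1)}(\bb)\) as \(t\to\infty\). So for each \(\theta\), \eqref{eqn:decrease} holds for large \(t\) with \(\bb\) in place of \(\ba\). In particular, \(Y\) eventually cannot cross upward through any given positive level outside the finite set \(\CS(\bb)\). It therefore has a limit \(\nu_*\).

Suppose that \(\nu_*\notin\CS(\bb)\). By \eqref{eqn:decrease} and \eqref{eqn:q-integral}, \(\nu_*=0\). Corollary~\ref{cor:gap}(a) then gives \(T>\eta\dt\) for large \(t\), so \(X\geq\eta^2/2\) by \eqref{eqn:X}. By \eqref{eqn:q}, \(q\) decays exponentially, which contradicts \eqref{eqn:q-integral}.

{\textit{Step 4: the rate}}.
By \eqref{eqn:L},
\[
\ddt L^2=4\pi Y-\frac{2LR}{\sm^2}~.
\]
Since \(q\leq1\), we have \(\dt\leq\sm\) and \(L\leq\Ld\). By \eqref{eqn:variance} and Corollary~\ref{cor:gap}(c),
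\begin{align}\label{eqn:error}
0\leq\frac{LR}{\sm^2}\leq C\,\frac{\Ld^2T^2}{\dt}=-2C\log^2(1/\dt)\,\ddt\dt~,
\end{align}
which is integrable in time. Hence \(L^2/t\to4\pi\nu_*\). Finally, \(\Ld-L=-\frac12\log q=O(\log L)\).
\end{proof}

It remains to compare \(L\) with the size of the gradient.

\begin{lem}\label{lem:gradient}
Every smooth map of nonzero degree satisfies \(\max|\dd u|\geq c/\sm\). In the situation of Proposition~\ref{prop:rate}, if \(\nu_*<\nu'(\bb)\), then \(\max|\dd u(\,\cdot\,,t)|\leq C/\dt(t)\) for large \(t\).
\end{lem}

\begin{proof}
A map of nonzero degree is surjective, so \(|u-\bar u|\geq1\) at some point. Then \(|u-\bar u|\geq\frac12\) on a ball of radius \(1/(2\max|\dd u|)\). This gives the lower bound.

For the upper bound, let \(t_n\to\infty\). It suffices to bound \(\dt\max|\dd u|\) along a subsequence. By \eqref{eqn:L} and \eqref{eqn:error}, \(L(t)-L(t-2)\to0\). Since \(\dt^2=\pi Ye^{-2L}/L\) and \(Y\to\nu_*>0\), we have \(\dt(t-2)/\dt(t)\to1\). Therefore
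\[
\int_{t_n-2}^{t_n}T^2\,\dd t=o(\dt(t_n)^2)\quad\text{and}\quad\int_{t_n-2}^{t_n}T\,\dd t=o(\dt(t_n))~.
\]
Choose \(s_n\in[t_n-2,t_n-1]\) with \(T(s_n)=o(\dt(s_n))\). By Proposition~\ref{prop:limit}(c), applied at \(\bb\), the energy of \(u(s_n)\) in every ball of radius \(2r\dt(s_n)\) is at most \(\ep_0/2\).

Apply \eqref{eqn:local-energy} to a cutoff function with Lipschitz constant \(1/(r\dt(s_n))\). The energy in every ball of radius \(r\dt(s_n)\) is then at most \(\ep_0/2+o(1)\) throughout \([s_n,t_n]\). The gradient estimate in Section~\ref{sec:flow} gives \(\max|\dd u(\,\cdot\,,t_n)|\leq C/\dt(t_n)\).
\end{proof}

\begin{thm}\label{thm:main}
Let \(\ba=(a_1,\ldots,a_d)\) be admissible, let \(\nu(\ba)<y<\nu'(\ba)\), and let \(\ep>0\). There is an \(\ep'>0\) with the following property. Suppose that \(u_0\in\CN_{\ep'}(\ba)\) is smooth and nonconstant, and that \(Y(u_0)\leq y\). Then the solution starting at \(u_0\) is smooth for all time, and converges to a constant in \(L^2\). Moreover,
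\[
e(u(t))\,\dd A\to4\pi\sum_{i=1}^d[b_i]\quad\text{with}\quad\dist(a_i,b_i)\leq\ep~,
\]
and \eqref{eqn:rate} holds. The set of such \(u_0\) contains a nonempty open set of maps of degree \(d\).
\end{thm}

\begin{proof}
We have \(y\notin\CS(\ba)\). For small \(\ep'\), \(q(0)\leq\pi y/L\leq\kp\). So Proposition~\ref{prop:rate} applies, and \(\nu_*\leq y\).

If \(I\neq\{1,\ldots,d\}\), then \(\bb\) is close to a proper part of \(\ba\). For small \(\ep\), every element of \(\CS(\bb)\) would exceed \(y\), which is impossible. Hence all \(d\) bubbles are present at infinite time, and \(E\to4\pi d\). Taking \(f=1\) in \eqref{eqn:neighborhood} gives \(E(u_0)\leq4\pi d+\ep'<4\pi d+\ep_0\). So there is no singular time.

By continuity, \(\nu'(\bb)>y\geq\nu_*\), and therefore \(\nu_*=\nu(\bb)\). Now \eqref{eqn:rate} follows from \eqref{eqn:limit-rate} and Lemma~\ref{lem:gradient}. Finally, for small \(s\), the hypotheses hold for every map that is sufficiently \(C^1\)-close to the map \(u_s\) of Lemma~\ref{lem:initial}.
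\end{proof}

In degree one, no assumption on the location of the bubble is needed.

\begin{thm}\label{thm:degree-one}
Let \(\Sm\) have positive genus. There are \(\ep,\kp>0\) such that the following hold for smooth maps of degree one.
\begin{enumerate}
\item[(a)] Suppose that
\begin{align}\label{eqn:criterion}
E(u_0)-4\pi\leq\min\Bigl\{\ep,\ \kp\int|u_0-\bar u_0|^2\Bigr\}~.
\end{align}
Then the solution is smooth for all time, its energy concentrates at one point \(b\), and \eqref{eqn:rate} holds with \(\nu=B(b)\).
\item[(b)] Suppose that a solution is smooth for all time and \(E\to4\pi\). Then either the conclusion of {\rm(a)} holds, or
\[
E(u(t))-4\pi\leq Ce^{-\kp t}\quad\text{and}\quad\max|\dd u(\,\cdot\,,t)|\geq c\,e^{\kp t/2}~.
\]
\item[(c)] The initial maps for which the conclusion of {\rm(a)} holds form a nonempty open set. The points \(b\) that occur are dense in \(\Sm\).
\end{enumerate}
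\end{thm}

\begin{proof}
We use the following consequence of \cite[Theorem~1.1]{RW}. For every degree one map with small \(\dt\), one has \(\sm\leq C\dt\sqrt\Ld\), and there is a point \(a\) such that the energy outside \(B_r(a)\) is at most \(C\dt^2/r^2\) for all small \(r\). That theorem is stated for the metric of constant curvature, and these bounds are unaffected by a conformal change, up to constants. Thus \(u\in\CN_{o(1)}(a)\) as \(\dt\to0\).

Note that \(\CN_\ep(a)\subset\CN_{\ep+4\pi\dist(a,a')}(a')\). Since \(\Sm\) is compact, there are \(\ep<\ep_0\) and \(\kp<1\) such that \eqref{eqn:criterion} implies the hypotheses of Proposition~\ref{prop:rate} at one of finitely many points. That proposition shows that a bubble is present at infinite time. Hence \(E\to4\pi\), and there is no singular time. Since \(\CS(b)=\{B(b)\}\) and \(\nu'(b)=\infty\), part (a) follows from \eqref{eqn:limit-rate} and Lemma~\ref{lem:gradient}.

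For (b), part (a) applies if \(q\leq\kp\) at some sufficiently late time. Otherwise \(q>\kp\) for all large \(t\). Then \(T^2\geq\kp\dt^2\) by \eqref{eqn:X}, so \(\dt^2\leq Ce^{-\kp t}\). The gradient bound follows from \(\sm\leq\dt/\sqrt\kp\) and Lemma~\ref{lem:gradient}.

For (c), suppose that the conclusion of (a) holds. By the proof of (b) and Proposition~\ref{prop:rate}, \(q\to0\). So \eqref{eqn:criterion} holds with strict inequality at a late time. By continuous dependence on a compact time interval, the same is true for nearby initial maps. The remaining assertions follow from Theorem~\ref{thm:main}, since every point is admissible.
\end{proof}

Theorem~\ref{thm:intro} follows from Lemma~\ref{lem:admissible} and Theorems~\ref{thm:main} and \ref{thm:degree-one}.

\begin{rmk}
Since \(\int B=\gamma\), the average of the Bergman density is \(\gamma/|\Sm|\). When \(B\) is not constant, Theorem~\ref{thm:degree-one}(c) shows that the constant in \eqref{eqn:rate} depends on the initial map, through the position of the bubble.
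\end{rmk}

On a flat torus, \(B=1/|\Sm|\). By \cite[Corollary~1.6]{Rupflin}, a degree one solution that is smooth for all time, with initial energy below \(12\pi\), converges to a single bubble. Its energy therefore tends to \(4\pi\).

\begin{cor}
Let \(\Sm\) be a flat torus. Let \(u_0:\Sm\to S^2\) be smooth, of degree one, with \(E(u_0)<12\pi\). Then the flow becomes singular in finite time, or it is smooth for all time and \(\max|\dd u|\) grows at least exponentially, or it is smooth for all time and
\[
\lim_{t\to\infty}\frac{\log\max|\dd u(\,\cdot\,,t)|}{\sqrt t}=2\sqrt{\frac{\pi}{|\Sm|}}~.
\]
The last case occurs for a nonempty open set of initial maps.
\end{cor}

\end{document}
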